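\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}

\begin{document}

\title[The biharmonic obstacle problem]{Flat free boundaries in the biharmonic\\ obstacle problem are smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the obstacle problem for the bilaplacian in any dimension, with a smooth obstacle satisfying $\Delta^2\varphi>0$. We show that if the contact set is close to a half-space at one small scale, then the free boundary is locally a $C^\infty$ hypersurface and the solution is locally $C^{2,1}$. No a priori regularity or connectivity of the non-contact set is assumed. We also show that the free boundary has measure zero, and that smooth free boundaries are stable under perturbations.

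The proofs rest on two boundary Harnack inequalities with right hand side. One compares the solution with its own Laplacian, and the other compares two clamped plates.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The biharmonic obstacle problem describes an elastic plate constrained to lie above an obstacle $\varphi$. The plate $u$ minimizes $\int|\Delta u|^2$ among the functions $u\ge\varphi$ with given boundary data. Frehse proved that minimizers belong to $H^3_{\rm loc}$ and to $C^{1,1}_{\rm loc}$ \cite{Fre71,Fre73}. Caffarelli and Friedman \cite{CF79} proved that in the plane they are $C^2$, and that near a contact point with $\Delta u>\Delta\varphi$ the contact set is contained in a $C^1$ curve.

Much less is known where the plate rests on a set with nonempty interior. There one expects $u-\varphi$ to grow like the cube of the distance to a smooth free boundary, in analogy with Caffarelli's theory for the Laplacian \cite{Caf77}. The best result we know of is due to Aleksanyan \cite{Ale19}. For the zero obstacle, she proved that the free boundary is $C^{1,\alpha}$ if the solution is close to $\frac16(x_n)_+^3$ and the non-contact set is \textbf{assumed} to be a non-tangentially accessible (NTA) domain. To our knowledge, no theorem of this kind was available without an a priori condition at all scales, even in the plane.

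The obstruction is the lack of a comparison principle. A solution that looks one-dimensional at some scale could lift off on the flat side by a tiny amount, or touch the obstacle along a perforated surface. Such defects could become dominant at smaller scales.

Here we rule them out when $\Delta^2\varphi>0$, which is the counterpart of the usual condition $\Delta\varphi<0$ in the second order problem. Our approach bears some resemblance to the work of Ros-Oton and Torres-Latorre \cite{RT21}; see also \cite{AS19,AKS23,DS20}. They showed that the boundary Harnack inequality survives a right hand side when the function in the denominator is nondegenerate enough to absorb it, and deduced the regularity of free boundaries in second order obstacle problems. We write the plate equation as a system of two second order equations with right hand side, and carry out a comparison \textbf{between the two unknowns of the system}.

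\subsection{Setting}
Let $n\geq2$, $w=u-\varphi$ and $f=\Delta^2\varphi$. In view of \cite{Fre73}, we call \emph{solution} any $w\in C^{1,1}(B_1)$ that satisfies, in the sense of distributions,
\begin{equation}\label{eq:problem}
\left\{
\begin{array}{rcll}
w&\ge&0&\text{in }B_1\\
\Delta^2w+f&\ge&0&\text{in }B_1\\
\Delta^2w+f&=&0&\text{in }\{w>0\}.
\end{array}\right.
\end{equation}
This is also the model for a plate with load $f$ above a flat floor. Unless otherwise stated, we assume that $f\in C^\infty(B_1)$ and that, for some $0<\tau\le1\le M$,
\begin{equation}\label{eq:bounds}
f\ge\tau,\qquad \|w\|_{C^{1,1}(B_1)}+\|f\|_{C^1(B_1)}\le M.
\end{equation}
Constants that depend only on $n$, $\tau$ and $M$ are called \emph{universal}. We write
$$\Omega=\{w>0\},\qquad\Lambda=\{w=0\},\qquad\Gamma=\p\Omega\cap B_1.$$

\begin{defn}
A point $x_0\in\Gamma$ is \emph{regular} if the following holds in a neighbourhood of $x_0$. The set $\Gamma$ is a $C^\infty$ hypersurface, $w$ vanishes on one side of it, and on the other side $w$ is $C^\infty$ up to $\Gamma$ and comparable to $d(\cdot,\Gamma)^3$.
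\end{defn}

\subsection{Main results}
Our main theorem only involves the shape of the contact set at a single scale.

\begin{thm}\label{thm:main}
There is a universal $\delta>0$ with the following property. Let $w$ satisfy \eqref{eq:problem}--\eqref{eq:bounds} and let $x_0\in\Gamma\cap B_{1/2}$. Assume that, for some $r\in(0,\delta]$ and $e\in\mathbb S^{n-1}$,
\begin{equation}\label{eq:flat}
\begin{aligned}
w&=0\quad\text{in }B_r(x_0)\cap\{(x-x_0)\cdot e\le-\delta r\},\\
w&>0\quad\text{in }B_r(x_0)\cap\{(x-x_0)\cdot e\ge\delta r\}.
\end{aligned}
\end{equation}
Then $x_0$ is regular. In particular, $w$ is $C^{2,1}$ near $x_0$.
\end{thm}

Conversely, \eqref{eq:flat} holds at every regular point for small $r$. Thus the theorem characterizes regular points.

\begin{obs}
Some comments on the scope of the theorem are in order.
\begin{itemize}
\item The $C^{2,1}$ regularity is optimal, as shown by the solution $\frac16(x_n)_+^3-\frac1{24}(x_n)_+^4$, with $f=1$.
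\item The first line of \eqref{eq:flat} cannot be dropped. The function $\frac12|x|^2-\frac{|x|^4}{8n(n+2)}$ is a solution with $f=1$ whose contact set is a point.
\item If $f<0$, then $\Lambda$ has empty interior and there are no regular points. The borderline case $f\equiv0$ of \cite{Ale19} is not covered by Theorem \ref{thm:main}, although the step from $C^{1,\alpha}$ to $C^\infty$, Proposition \ref{prop:smooth}, applies to it.
\item We do not classify the points that are not regular.
\end{itemize}
\end{obs}

The next result holds at every free boundary point.

\begin{thm}\label{thm:nondeg}
Let $w$ satisfy \eqref{eq:problem}--\eqref{eq:bounds}. For all $x_0\in\overline\Omega\cap B_{1/2}$ and $r\le1/8$,
$$\sup_{B_r(x_0)}w\ge cr^4\qquad\text{and}\qquad|\Omega\cap B_r(x_0)|\ge cr^n,$$
with $c>0$ universal. In particular, $\Gamma\cap B_{1/2}$ has Lebesgue measure zero.
\end{thm}

Together, the two theorems give a local counterpart of Schaeffer's stability theorem for the Laplacian \cite{Sch75}.

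\begin{cor}\label{cor:stability}
Let $w_j$ and $w$ satisfy \eqref{eq:problem}--\eqref{eq:bounds} with the same $\tau$ and $M$, and possibly different right hand sides. Assume that $w_j\to w$ uniformly and that $x_0\in B_{1/2}$ is a regular point of $w$. Then there is a neighbourhood of $x_0$ in which, for large $j$, all free boundary points of $w_j$ are regular.
\end{cor}

\subsection{Two boundary Harnack inequalities}
The function $v=\Delta w$ satisfies
$$\Delta w=v,\qquad\Delta v=-f\qquad\text{in }\Omega.$$
Our first inequality bounds $w$ in terms of $v$. Since nothing is known about $\Omega$, the distance to the boundary is replaced by a quantity of potential theory. Below, $\kappa\in(0,1/2]$ is a dimensional constant, fixed in Lemma \ref{lem:density}.

\begin{defn}\label{defn:screened}
A point $x\in\Omega$ is \emph{screened at scale $\rho$} if $\overline{B_\rho(x)}\subset B_{3/4}$ and there is a function $\omega$, continuous on $\Omega\cap\overline{B_\rho(x)}$ and subharmonic in $\Omega\cap B_\rho(x)$, such that
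$$\omega\le1,\qquad\omega\le0\ \text{ on }\Omega\cap\p B_\rho(x),\qquad\omega(x)\ge\kappa.$$
\end{defn}

Informally, a Brownian motion started at $x$ meets $\Lambda$ before leaving $B_\rho(x)$ with probability at least $\kappa$.

\begin{thm}\label{thm:BH}
Let $w$ satisfy \eqref{eq:problem}--\eqref{eq:bounds}. If $x\in\Omega$ is screened at scale $\rho$, then
$$w(x)\le C_1\rho^2\big(\Delta w(x)+C_1\rho^2\big),$$
with $C_1$ universal.
\end{thm}

We pair this with a maximum principle for the quotient of the two functions, in which $f$ provides the nondegeneracy. The outcome is that $\Omega$ has no narrow passages (Proposition \ref{prop:passage}). This replaces the NTA assumption.

The second inequality is applied to the derivatives of $w$, and yields the higher regularity. It is a fourth order version of the estimate of De Silva and Savin \cite{DS15}.

\begin{thm}\label{thm:BH_plate}
Let $k\ge1$, $\alpha\in(0,1)$ and $D=\{x_n>\gamma(x')\}$, with $\gamma\in C^{k,\alpha}$ and $\gamma(0)=0$. Let $u_1,u_2\in C^{k+1,\alpha}(\overline D\cap B_1)$ satisfy
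$$\Delta^2u_i=g_i\ \text{ in }D\cap B_1,\qquad u_i=|\nabla u_i|=0\ \text{ on }\p D\cap B_1,$$
with $g_i\in C^\infty(B_1)$. Assume that $\p_\nu^2u_2\ne0$ on $\p D\cap B_1$, where $\nu$ is the inner normal. Then the boundary value $\p_\nu^2u_1/\p_\nu^2u_2$ of the quotient $u_1/u_2$ belongs to $C^{k,\alpha}(\p D\cap B_{1/2})$.
\end{thm}

\subsection{Plan of the paper}
Section \ref{sect:prelim} collects some basic estimates and a pointwise inequality for $\sqrt w$. Section \ref{sect:BH} contains the proofs of Theorems \ref{thm:BH} and \ref{thm:nondeg}, and Section \ref{sect:plate} that of Theorem \ref{thm:BH_plate}. In Section \ref{sect:FB} we apply these results to prove Theorem \ref{thm:main} and Corollary \ref{cor:stability}.

\section{Preliminaries}\label{sect:prelim}

Throughout, $v=\Delta w$ and $\psi=\sqrt w$. Both functions are smooth in $\Omega$, and $v=0$ a.e.\ in $\Lambda$.

\subsection{Linear estimates}
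Besides the usual interior estimates, we use two classical boundary estimates. See \cite{ADN59} for the first, and \cite[Corollary 8.36 and Theorem 6.19]{GT} for the second.
\begin{itemize}
\item[(E1)] Let $\phi\in H^2(B_1)$ vanish in $\{x_n<0\}$ and satisfy $\Delta^2\phi=g$ in $B_1^+=B_1\cap\{x_n>0\}$. Then
$$\|\phi\|_{C^{3,3/4}(\overline{B_{1/2}^+})}\le C\big(\|\phi\|_{L^2(B_1)}+\|g\|_{L^\infty(B_1^+)}\big).$$
If $g$ is constant, the same bound holds for derivatives of every order.
\item[(E2)] Let $D$ be a $C^{k,\alpha}$ domain, $k\ge1$. Let $\phi$ be Lipschitz in $\overline D\cap B_1$, vanish on $\p D\cap B_1$, and satisfy $\Delta\phi=\operatorname{div}F$ in $D\cap B_1$ with $F\in C^{k-1,\alpha}(\overline D\cap B_1)$. Then $\phi\in C^{k,\alpha}(\overline D\cap B_{1/2})$.
\end{itemize}

\begin{lem}\label{lem:basic}
Let $w_1,w_2$ solve \eqref{eq:problem} with bounded right hand sides $f_1,f_2$ of any sign. The following holds with $C=C(n)$.
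\begin{itemize}
\item[(a)] If $w_1(x)>0$ and $B_t(x)\subset B_1$, then
$$\Delta w_1(x)\le\min\Big\{\fint_{B_t(x)}\Delta w_1,\ \frac C{t^2}\sup_{B_t(x)}w_1\Big\}+Ct^2\|f_1\|_{L^\infty}.$$
\item[(b)] $\|w_1-w_2\|_{H^2(B_{1/2})}\le C\big(\|w_1-w_2\|_{L^2(B_1)}+\|f_1-f_2\|_{L^\infty}\big)$.
\end{itemize}
\end{lem}

\begin{proof}
The function $\Delta w_1+\frac1{2n}\|f_1\|_{L^\infty}|\cdot-x|^2$ is subharmonic in $B_1$ and continuous near $x$. Hence its value at $x$ is at most any of its radial averages. Using the average on $B_t(x)$, or a smooth radial weight and two integrations by parts, we get (a).

For (b), let $z=w_1-w_2$. The measure $\mu_i=\Delta^2w_i+f_i$ is nonnegative and supported in $\{w_i=0\}$. Thus $z\,(\mu_1-\mu_2)=-w_2\mu_1-w_1\mu_2\le0$, and for any cutoff function $\zeta$,
$$\int\Delta z\,\Delta(\zeta^4z)\le\int\zeta^4|z|\,|f_1-f_2|.$$
The usual proof of the Caccioppoli inequality for the bilaplacian uses only this relation, and gives (b).
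\end{proof}

\subsection{A pointwise inequality}
The next lemma makes up for the missing maximum principle. Inequalities of this type are known for entire positive solutions of fourth order equations; see \cite{FWX15} and especially \cite{NNP18}. Here we need a local version that holds up to the free boundary.

\begin{lem}\label{lem:sqrt}
There is a universal $C_0$ such that $\Delta\psi\ge-C_0$ in $\Omega\cap B_{3/4}$. Equivalently,
\begin{equation}\label{eq:modica}
v\ge2|\nabla\psi|^2-2C_0\psi\quad\text{in }\Omega\cap B_{3/4}.
\end{equation}
\end{lem}

\begin{proof}
The two statements are equivalent because $v=2\psi\Delta\psi+2|\nabla\psi|^2$. Let $R=7/8$ and $Y=-\Delta\psi$. Since $w\ge0$ is $C^{1,1}$, we have $|\nabla w|^2\le Cw$ in $B_R$. Hence $|\nabla\psi|\le C$ and $Y\le C/\psi$ in $\Omega\cap B_R$.

In $\Omega$ we compute
$$-f=\Delta^2(\psi^2)=2\psi\Delta^2\psi+8\nabla\psi\cdot\nabla\Delta\psi+2(\Delta\psi)^2+4|D^2\psi|^2.$$
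In terms of the operator $L=\psi\Delta+4\nabla\psi\cdot\nabla$, this reads
$$LY=Y^2+2|D^2\psi|^2+\frac f2\ge\Big(1+\frac2n\Big)Y^2.$$
Let $p=1+1/n$ and $\Phi=A(R^2-|x|^2)^{-2}$, with $A$ large. Then
$$L\psi^{-p}=p\psi^{-p}Y+p(p-3)\psi^{-p-1}|\nabla\psi|^2\le p\psi^{-p}Y,\qquad L\Phi\le\frac CA\Phi^2.$$

For $\varepsilon>0$, the function $Y-\Phi-\varepsilon\psi^{-p}$ tends to $-\infty$ at the boundary of $\Omega\cap B_R$, because $p>1$. If it were positive somewhere, it would have a positive maximum. At that point $Y>\Phi$ and $Y>\varepsilon\psi^{-p}$, so
$$0\ge L(Y-\Phi-\varepsilon\psi^{-p})\ge\Big(1+\frac2n-\frac CA-p\Big)Y^2=\Big(\frac1n-\frac CA\Big)Y^2.$$
This is impossible for a large universal $A$. Letting $\varepsilon\to0$ gives $Y\le\Phi$, which proves the lemma.
\end{proof}

\subsection{Rescalings}
For $B_r(z)\subset B_{3/4}$ and $N>0$, we consider
\begin{equation}\label{eq:rescaling}
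\tilde w(x)=\frac{w(z+rx)}N,\qquad\lambda=\frac{r^4}N,
\end{equation}
possibly after a rotation. Then $\tilde w$ solves \eqref{eq:problem} with right hand side $\tilde f=\lambda f(z+r\,\cdot)$, so $\tau\lambda\le\tilde f\le M\lambda$. By \eqref{eq:modica},
\begin{equation}\label{eq:v_below}
\Delta\tilde w\ge-2C_0\sqrt{\lambda\tilde w}
\end{equation}
pointwise in $\{\tilde w>0\}$, and a.e.\ in $B_1$.

\begin{lem}\label{lem:compact}
If $\|\tilde w\|_{L^2(B_1)}+\lambda\le A$ and $s<1$, then $\|\tilde w\|_{C^{1,1/2}(B_s)}$ and $\|\Delta\tilde w\|_{L^\infty(B_s)}$ are bounded in terms of $A$, $s$ and universal constants.
\end{lem}

\begin{proof}
By \eqref{eq:v_below}, $\Delta\tilde w\ge-C(1+\tilde w)$. The local maximum principle \cite[Theorem 8.17]{GT} gives a local bound for $\tilde w$. Then $\Delta\tilde w$ is locally bounded below by \eqref{eq:v_below} and above by Lemma \ref{lem:basic}(a). Interior estimates for the Laplacian finish the proof.
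\end{proof}

\section{Proof of Theorems \ref{thm:BH} and \ref{thm:nondeg}}\label{sect:BH}

\subsection{Upper bound for the quotient}
We start with a simple sufficient condition for a point to be screened. Let $c_n\in(0,1)$ be the mean of $(x_n)_+$ on $\p B_1$.

\begin{lem}\label{lem:density}
There is a dimensional $\kappa\in(0,c_n/2]$ for which the following holds. If $x\in\Omega$, $\overline{B_\rho(x)}\subset B_{3/4}$ and
$$|\Lambda\cap B_{\rho/2}(x)|\ge8^{-n}|B_{\rho/2}|,$$
then $x$ is screened at scale $\rho$.
\end{lem}

\begin{proof}
Let $\omega$ solve $-\Delta\omega=2n\rho^{-2}\chi_{\Lambda\cap B_{\rho/2}(x)}$ in $B_\rho(x)$, with zero boundary values. Then $\omega$ is harmonic in $\Omega\cap B_\rho(x)$, and $\omega\le1-|\cdot-x|^2/\rho^2\le1$. The Green function of $B_\rho(x)$ with pole $x$ is at least $c\rho^{2-n}$ in $B_{\rho/2}(x)$, so $\omega(x)\ge c(n)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BH}]
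Let $\omega$ be as in Definition \ref{defn:screened}, and set
$$\psi_0=\psi(x),\qquad T=\frac{\rho^2}{n\kappa},\qquad D=B_\rho(x)\cap\{0<\psi<2\psi_0\}.$$
By \eqref{eq:modica}, the function $W=v+4C_0\psi_0$ is nonnegative in $D$, and it is superharmonic there. By Lemma \ref{lem:sqrt},
$$\Delta(\psi-\psi_0)^2=v-2\psi_0\Delta\psi\le W.$$
Hence $U=(\psi-\psi_0)^2+TW$ is nonnegative and satisfies $\Delta U\le W\le U/T$ in $D$.

On the other hand, the function
$$\tilde\omega(y)=\omega(y)-\frac\kappa2\Big(1-\frac{|y-x|^2}{\rho^2}\Big)$$
satisfies $\tilde\omega\le1$ and $\Delta\tilde\omega\ge1/T\ge\tilde\omega/T$ in $D$.

We compare $\psi_0^2\tilde\omega$ with $U$ on $\p D$. At points where $\psi\in\{0,2\psi_0\}$ we have $\liminf U\ge\psi_0^2$. The remaining points lie on $\Omega\cap\p B_\rho(x)$, where $\tilde\omega\le0$. The maximum principle for $\Delta-1/T$ gives $\psi_0^2\tilde\omega\le U$ in $D$. At $x$ this becomes
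$$\frac\kappa2\psi_0^2\le T\big(v(x)+4C_0\psi_0\big).$$
By Young's inequality,
$$w(x)\le\frac{4T}\kappa\Big(v(x)+\frac{16C_0^2T}\kappa\Big).$$
The last bracket is positive because $w(x)>0$. We may therefore enlarge both constants to a common value $C_1$.
\end{proof}

\subsection{Lower bound for the quotient}
The next lemma adapts to the quotient $w/v$ the comparison with a paraboloid that gives nondegeneracy in the classical obstacle problem \cite{Caf77}. The weight $w^\beta$ and the constant $b$ will only be needed in Lemma \ref{lem:doubling}. Let $K=8/\tau$.

\begin{lem}\label{lem:quotient}
There are universal $\sigma,\beta\in(0,1)$ such that the following holds. Let $D$ be open, with $\overline D\subset B_{3/4}$. Let $x_0\in\Omega\cap D$ and $b\ge0$, and assume that
$$W:=v+2\sigma|x-x_0|^2+b$$
is positive on $\Omega\cap\p D$. Then $W>0$ in $\Omega\cap\overline D$, and
$$F:=w^\beta\Big(\frac wW-K\sigma|x-x_0|^2\Big)$$
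attains a positive maximum over $\Omega\cap\overline D$. Every maximum point either lies on $\p D$ or satisfies $W<2b$.
\end{lem}

\begin{proof}
For small $\sigma$ we have $\Delta W=-f+4n\sigma\le-\tau/2$ in $\Omega$. By \eqref{eq:modica}, at every $y\in\Gamma\cap\overline D$ we have $\liminf W\ge2\sigma|y-x_0|^2>0$. The minimum principle gives $W>0$ in $\Omega\cap\overline D$. Moreover, $F$ tends to zero at $\Gamma$ and $F(x_0)>0$, so a positive maximum is attained.

Suppose that it is attained at a point $x\in D$ where $W\ge2b$. Write
$$q=\frac wW,\qquad G=q-K\sigma|x-x_0|^2,\qquad\xi=\frac{\nabla w}w,\qquad X=1+\frac\psi W.$$
All the relations below are evaluated at $x$, where $0<G\le q$. From \eqref{eq:modica} and $v\le W$,
\begin{equation}\label{eq:X}
q|\xi|^2=\frac{4|\nabla\psi|^2}W\le CX,\qquad-\frac{qv}w=-\frac vW\le CX.
\end{equation}

Since $\beta\log w+\log G$ has a maximum at $x$,
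$$\nabla G=-\beta G\xi,\qquad\Delta G\le G\Big((\beta+\beta^2)|\xi|^2-\beta\frac vw\Big)\le C\beta X.$$
Consequently,
\begin{equation}\label{eq:q_above}
\Delta q\le2nK\sigma+C\beta X.
\end{equation}
Also $\nabla q=2K\sigma(x-x_0)-\beta G\xi$ and $K\sigma|x-x_0|^2\le q$. By \eqref{eq:X},
$$|\xi\cdot\nabla q|\le2\sqrt{K\sigma}\,\sqrt q\,|\xi|+\beta q|\xi|^2\le C(\sqrt\sigma+\beta)X.$$

We now use the equation $\Delta(qW)=v$. Since $\nabla W/W=\xi-\nabla q/q$, it gives
$$\Delta q=\frac{v-q\Delta W}W-2\xi\cdot\nabla q+\frac{2|\nabla q|^2}q.$$
By the choice of $K$, we have $\tau q/4\ge2\sigma|x-x_0|^2$. Therefore
$$v-q\Delta W\ge v+\frac{\tau q}2\ge W-b+\frac{\tau q}4\ge\frac W2+\frac{\tau q}4.$$
As $q/W=(X-1)^2$, we obtain
$$\Delta q\ge\frac12+\frac\tau4(X-1)^2-C(\sqrt\sigma+\beta)X\ge\Big(\frac\tau8-C(\sqrt\sigma+\beta)\Big)X.$$
Since $X\ge1$, this contradicts \eqref{eq:q_above} if $\sigma$ and $\beta$ are small.
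\end{proof}

Combining the two bounds, we find that no point of $\Omega$ can be enclosed by well screened points.

\begin{prop}\label{prop:passage}
There is a universal $\eta\in(0,1/8]$ with the following property. Let $D$ be open, with $\overline D\subset B_{3/4}$, and let $x_0\in D$. If every $x\in\Omega\cap\p D$ is screened at some scale $\rho\le\eta|x-x_0|$, then $w(x_0)=0$.
\end{prop}

\begin{proof}
Choose $\eta$ with $C_1\eta^2\le\sigma$. Suppose that $x_0\in\Omega$, and let $W$ and $F$ be as in Lemma \ref{lem:quotient} with $b=0$. On $\Omega\cap\p D$, Theorem \ref{thm:BH} gives
$$0<w\le\sigma|x-x_0|^2\big(v+\sigma|x-x_0|^2\big)\le\sigma|x-x_0|^2W.$$
Thus $W>0$ and $F\le0$ on $\Omega\cap\p D$. Neither alternative in Lemma \ref{lem:quotient} can hold, a contradiction.
\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
By approximation, we may assume that $x_0\in\Omega$. Let $\rho=\eta r/2$. By Proposition \ref{prop:passage}, some $x\in\Omega\cap\p B_{r/2}(x_0)$ is not screened at scale $\rho$. By Lemma \ref{lem:density}, $\Omega$ fills at least half of $B_{\rho/2}(x)$, which gives the measure bound. Hence $\Gamma$ has no density points in $B_{1/2}$, and $|\Gamma\cap B_{1/2}|=0$.

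Suppose now that $w\le\varepsilon^4r^4$ in $B_r(x_0)$, with $\varepsilon<1/4$. By \eqref{eq:modica} and Lemma \ref{lem:basic}(a) with $t=\varepsilon r$, we have $|v|\le\theta:=C\varepsilon^2r^2$ in $\Omega\cap B_{3r/4}(x_0)$. The function
$$\omega(y)=1-\frac{|y-x|^2}{\rho^2}-\frac{2n}{\tau\rho^2}\big(v(y)+\theta\big)$$
is subharmonic in $\Omega$. It satisfies $\omega\le1$ in $\Omega\cap B_\rho(x)$ and $\omega\le0$ on $\Omega\cap\p B_\rho(x)$. If $\varepsilon$ is below a universal constant, then $\omega(x)\ge1/2\ge\kappa$. This contradicts the choice of $x$.
\end{proof}

\section{The boundary Harnack inequality for clamped plates}\label{sect:plate}

We follow the scheme of \cite{DS15}, with energy estimates in place of the maximum principle. Let $\mathcal P_m$ be the space of polynomials of degree at most $m$, with $\mathcal P_{-1}=\{0\}$. We write $|P|$ for the largest absolute value of a coefficient of $P$, and $\|\phi\|_r=(\fint_{B_r}\phi^2)^{1/2}$.

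\begin{proof}[Proof of Theorem \ref{thm:BH_plate}]
Extend $u_1$ and $u_2$ by zero outside $D$. The extensions belong to $H^2$. Fix a point of $\p D\cap\overline{B_{1/2}}$. After a rigid motion and after dividing $u_2$ by a constant, we assume that this point is the origin, that $\nu(0)=e_n$, and that $u_2=x_n^2+O(|x|^{2+\alpha})$ in $D$. The constants below are uniform with respect to the chosen point.

\emph{Step 1: the equation for $Pu_2$.} Let $T\in\mathcal P_{k+1}$ be the Taylor polynomial of $u_2|_{\overline D}$ at $0$, and let $E=u_2-T$. Then $|D^jE|\le C|x|^{k+1+\alpha-j}$ in $D$ for $j\le2$. For $P\in\mathcal P_k$, write $[\Delta^2,P]\phi=\Delta^2(P\phi)-P\Delta^2\phi$. In $D$ we have
$$\Delta^2(Pu_2)=Pg_2+[\Delta^2,P]T+[\Delta^2,P]E.$$
The last term equals $\operatorname{div}(4\Delta E\,\nabla P)$ plus terms with at most two derivatives of $E$. Let $\mathcal LP\in\mathcal P_{k-2}$ be the Taylor polynomial at $0$ of the smooth function $Pg_2+[\Delta^2,P]T$. Then
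\begin{equation}\label{eq:Pu}
\begin{gathered}
\Delta^2(Pu_2)=\mathcal LP+\operatorname{div}F+G,\\
|F|\le C|P||x|^{k-1+\alpha},\qquad|G|\le C|P||x|^{k-1}.
\end{gathered}
\end{equation}

If $P$ is homogeneous of degree $m$, then $\mathcal LP$ equals $\Delta^2(x_n^2P)$ plus terms of degree at least $m-1$. The map $P\mapsto\Delta^2(x_n^2P)$ sends the homogeneous polynomials of degree $m$ onto those of degree $m-2$, as one sees by solving recursively in powers of $x_n$. Correcting one degree at a time, we obtain two facts.
\begin{itemize}
\item The map $\mathcal L:\mathcal P_k\to\mathcal P_{k-2}$ has a bounded right inverse.
\item If $Q$ is homogeneous of degree $m\le k$ and $\Delta^2(x_n^2Q)=0$, there is $\hat Q\in\ker\mathcal L$ such that $|\hat Q|\le C|Q|$ and $\hat Q-Q$ only has terms of degree greater than $m$.
\end{itemize}
Call $P\in\mathcal P_k$ \emph{admissible} if $\mathcal LP$ is the Taylor polynomial of degree $k-2$ of $g_1$. For such $P$, the function $Z_P=u_1-Pu_2$ satisfies $\Delta^2Z_P=\operatorname{div}F+G$ in $D$. Here $F$ and $G$ obey the bounds in \eqref{eq:Pu}, with $1+|P|$ in place of $|P|$.

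\emph{Step 2: improvement of the approximation.} We claim that there are $\vartheta,\varepsilon\in(0,1/4)$ and $C_*$ with the following property. If $P$ is admissible and
$$r\le\varepsilon,\qquad1+|P|\le\varepsilon A,\qquad\|Z_P\|_r\le Ar^{k+2+\alpha},$$
then there is $Q\in\ker\mathcal L$, whose coefficients of degree $m$ are bounded by $C_*Ar^{k+\alpha-m}$, such that
$$\|Z_{P+Q}\|_{\vartheta r}\le A(\vartheta r)^{k+2+\alpha}.$$

Suppose that the claim fails along a sequence $\varepsilon_j\to0$, with $\vartheta$ and $C_*$ to be fixed below. The functions
$$\phi_j(x)=\frac{Z_{P_j}(r_jx)}{A_jr_j^{k+2+\alpha}}$$
satisfy $\|\phi_j\|_1\le1$. In the rescaled domains, $\Delta^2\phi_j=\operatorname{div}F_j+G_j$ with $F_j,G_j\to0$ uniformly. As $\phi_j$ and $\nabla\phi_j$ vanish on the boundary, we may test with $\zeta^4\phi_j$ and obtain a bound in $H^2_{\rm loc}(B_1)$.

The rescaled domains converge to $\{x_n>0\}$. Hence a subsequence converges in $L^2_{\rm loc}$ to some $\phi\in H^2_{\rm loc}(B_1)$ that vanishes in $\{x_n<0\}$ and is biharmonic in $B_1^+$. By (E1) and Taylor's formula,
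$$\Big|\phi-(x_n)_+^2\sum_{m=0}^kQ_m\Big|\le C|x|^{k+3}\quad\text{in }B_{1/4},$$
where $Q_m$ is homogeneous of degree $m$, $|Q_m|\le C$ and $\Delta^2(x_n^2Q_m)=0$.

Take $Q^j=A_j\sum_mr_j^{k+\alpha-m}\hat Q_m$, where $\hat Q_m$ is formed with the operator $\mathcal L$ at the $j$-th base point. Its coefficients satisfy the required bounds for a suitable $C_*$. Moreover,
$$\frac{(Q^ju_2)(r_jx)}{A_jr_j^{k+2+\alpha}}\longrightarrow(x_n)_+^2\sum_{m=0}^kQ_m\quad\text{uniformly in }B_1.$$
If $\vartheta$ is chosen with $C\vartheta^{k+3}\le\frac12\vartheta^{k+2+\alpha}$, we reach a contradiction for large $j$.

\emph{Step 3: conclusion.} Start from an admissible $P_0$, and iterate Step 2 at the radii $\vartheta^ir_0$. The corrections add up to at most $CAr_0^\alpha$ in norm. We choose first $r_0\le\varepsilon$ with $Cr_0^\alpha\le\varepsilon/2$, and then $A$ so large that $1+|P_0|\le\varepsilon A/2$ and $\|Z_{P_0}\|_{r_0}\le Ar_0^{k+2+\alpha}$. With these choices the hypotheses hold at every step, and the polynomials converge.

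In the original coordinates, we obtain for each $z\in\p D\cap\overline{B_{1/2}}$ a polynomial $P_z\in\mathcal P_k$, with $|P_z|\le C$, such that
$$\Big(\fint_{B_r(z)}|u_1-P_zu_2|^2\Big)^{1/2}\le Cr^{k+2+\alpha}\quad\text{for }r\le r_0.$$
In particular, $P_z(z)=\p_\nu^2u_1(z)/\p_\nu^2u_2(z)$.

Let $z,z'$ be two such points, with $s=|z-z'|$ small. The set $D\cap B_s(z)$ contains a ball of radius $cs$ on which $|u_2|\ge cs^2$. Comparing the two expansions on that ball gives $|P_z-P_{z'}|\le Cs^{k+\alpha}$ in $B_s(z)$. By Whitney's extension theorem \cite[Chapter VI]{Ste70}, the map $z\mapsto P_z(z)$ is the restriction of a $C^{k,\alpha}$ function.
\end{proof}

\section{Regularity of the free boundary}\label{sect:FB}

We first treat solutions that are close to a cubic profile. Afterwards we show that \eqref{eq:flat} forces this closeness at a smaller scale.

\subsection{$C^{1,\alpha}$ regularity}
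Let $\delta_0=\eta/32$, with $\eta$ from Proposition \ref{prop:passage}.

\begin{defn}\label{defn:eps}
Let $z\in\Gamma$ and $B_r(z)\subset B_{3/4}$. Let $\ell$ be a nonconstant affine function, and $a=|\nabla\ell|^3$. The triple $(z,r,\ell)$ is \emph{$\varepsilon$-flat} if
\begin{itemize}
\item[(i)] $\big(\fint_{B_r(z)}|w-\frac16\ell_+^3|^2\big)^{1/2}\le\varepsilon ar^3$ and $r\le\varepsilon a$;
\item[(ii)] $|\ell(z)|\le\delta_0|\nabla\ell|r$, and $w=0$ in $B_r(z)\cap\{\ell\le-\delta_0|\nabla\ell|r\}$.
\end{itemize}
Its \emph{normalized form} is the rescaling \eqref{eq:rescaling} with $N=ar^3$, rotated so that $\ell$ becomes $x_n-h$. Note that $|h|\le\delta_0$ and $\lambda=r/a\le\varepsilon$.
\end{defn}

The key point is that condition (ii) improves by itself.

\begin{lem}\label{lem:cleaning}
For each $t>0$ there is $\varepsilon>0$, depending only on $t$ and universal constants, such that the normalized form of any $\varepsilon$-flat triple satisfies $|h|\le t$ and
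$$\tilde w=0\ \text{ in }B_{1/2}\cap\{x_n\le-t\},\qquad\tilde w>0\ \text{ in }B_{1/2}\cap\{x_n\ge t\}.$$
\end{lem}

\begin{proof}
Let $w_j$ be normalized forms of $\varepsilon_j$-flat triples, with $\varepsilon_j\to0$ and $h_j\to h$. Write $v_j$, $f_j$, $\lambda_j$, $\Omega_j$ for the corresponding objects. It suffices to prove that, for each $t\in(0,1/2]$ and large $j$,
\begin{equation}\label{eq:clean}
w_j=0\ \text{ in }B_{1/2}\cap\{x_n\le h-t\},\qquad w_j>0\ \text{ in }B_{15/16}\cap\{x_n\ge h+t\}.
\end{equation}
Indeed, as the origin is a free boundary point, this also forces $h=0$.

By Lemma \ref{lem:compact}, $w_j\to\frac16(x_n-h)_+^3$ in $C^1_{\rm loc}(B_1)$. This gives the second half of \eqref{eq:clean}. Next we claim that, for some $\theta_j\to0$,
\begin{equation}\label{eq:vj}
\begin{aligned}
v_j&\ge(x_n-h)_+-\theta_j&&\text{in }\Omega_j\cap B_{7/8},\\
v_j&\le\theta_j&&\text{on }\Omega_j\cap B_{7/8}\cap\{x_n=h\}.
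\end{aligned}
\end{equation}
By interior estimates, $v_j\to x_n-h$ locally uniformly in $B_1\cap\{x_n>h\}$. By \eqref{eq:v_below}, $v_j\ge-C\sqrt{\lambda_j}$ in $\Omega_j\cap B_{7/8}$. These two facts give the first line. For the second, fix a small $s>0$. By the divergence theorem and the $C^1$ convergence, $\fint_{B_s(x)}v_j\le s+o(1)$ uniformly for $x\in B_{7/8}\cap\{x_n=h\}$. We apply Lemma \ref{lem:basic}(a) and let $s\to0$.

Now let $x_0\in B_{1/2}\cap\{x_n\le h-t\}$ and $D=B_{1/4}(x_0)\cap\{x_n<h\}$. We check the hypothesis of Proposition \ref{prop:passage}, which is invariant under rescaling. Let $x\in\Omega_j\cap\p D$.

\emph{Case 1: $|x-x_0|=1/4$.} For large $j$, $w_j$ vanishes in $B_1\cap\{y_n\le h-2\delta_0\}$, and hence in $B_{\delta_0}(x-3\delta_0e_n)$. By Lemma \ref{lem:density}, $x$ is screened at scale $8\delta_0=\eta|x-x_0|$.

\emph{Case 2: $x_n=h$.} Let $\rho=\eta t\le\eta|x-x_0|$. Let $H$ be the harmonic function in $B_\rho(x)$ with boundary values $(y_n-h)_+$, and set
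$$\omega=\frac{H-v_j-\theta_j}\rho.$$
Then $\Delta\omega=f_j/\rho\ge0$ in $\Omega_j\cap B_\rho(x)$. By \eqref{eq:vj}, we have $\omega\le1$, $\omega\le0$ on $\Omega_j\cap\p B_\rho(x)$, and $\omega(x)\ge c_n-2\theta_j/\rho$. For large $j$, uniformly in $x$, the last quantity is at least $\kappa$. So $x$ is screened at scale $\rho$.

Proposition \ref{prop:passage} gives $w_j(x_0)=0$, which proves \eqref{eq:clean}.
\end{proof}

We can now linearize around the cubic profile, in the spirit of \cite{Ale19}.

\begin{lem}\label{lem:improvement}
There are universal $\vartheta,\varepsilon_0\in(0,1/4)$ and $C$ such that the following holds. If $(z,r,\ell)$ is $\varepsilon$-flat with $\varepsilon\le\varepsilon_0$, then there is an affine function $\ell'$ such that $(z,\vartheta r,\ell')$ is $\vartheta^{1/2}\varepsilon$-flat and
$$\|\ell'-\ell\|_{L^\infty(B_r(z))}\le C\varepsilon|\nabla\ell|r.$$
\end{lem}

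\begin{proof}
Suppose that the statement fails along a sequence $\varepsilon_j\to0$, with $\vartheta$ and $C$ to be fixed below. Let $w_j$ be the normalized forms, and $\ell_j=x_n-h_j$. The function $\frac16(\ell_j)_+^3$ solves \eqref{eq:problem} with zero right hand side, and $0\le f_j\le M\varepsilon_j$. By Lemma \ref{lem:basic}(b),
$$\phi_j=\frac{w_j-\frac16(\ell_j)_+^3}{\varepsilon_j}$$
is universally bounded in $H^2(B_{1/2})$. A subsequence converges in $L^2(B_{1/2})$ to some $\phi\in H^2(B_{1/2})$.

By Lemma \ref{lem:cleaning}, $h_j\to0$, $\phi=0$ in $\{x_n<0\}$, and $|\Delta^2\phi|\le M$ in $B_{1/2}^+$. By (E1), there is an affine function $\ell_*$, with universally bounded coefficients, such that
$$\big|\phi-\tfrac12(x_n)_+^2\,\ell_*\big|\le C|x|^{15/4}\quad\text{in }B_{1/4}.$$
Set $\ell_j'=\ell_j+\varepsilon_j\ell_*$. Then $\frac1{6\varepsilon_j}\big((\ell_j')_+^3-(\ell_j)_+^3\big)\to\frac12(x_n)_+^2\,\ell_*$ uniformly in $B_1$. For a small universal $\vartheta$,
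$$\limsup_{j\to\infty}\frac1{\varepsilon_j}\Big(\fint_{B_\vartheta}\big|w_j-\tfrac16(\ell_j')_+^3\big|^2\Big)^{1/2}\le C\vartheta^{15/4}\le\frac12\vartheta^{7/2}.$$
Since $|\nabla\ell_j'|\to1$, the first condition in (i) holds at the new scale for large $j$. So does the second, because the new value of $\lambda$ is at most $2\vartheta\varepsilon_j\le\vartheta^{1/2}\varepsilon_j$. Finally, (ii) follows from Lemma \ref{lem:cleaning} and $\ell_j'\to x_n$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:C1alpha}
There is a universal $\varepsilon_1>0$ such that, if $(z_0,r,\ell)$ is $\varepsilon_1$-flat, then the following holds near $z_0$. The set $\Gamma$ is a $C^{1,1/2}$ graph, $\Omega$ lies on one side of it, and $w=0$ on the other side. Moreover, $w\in C^{3,1/2}(\overline\Omega)$, and $D^2w=0$, $D^3w\ne0$ on $\Gamma$.
\end{prop}

\begin{proof}
We work with the normalized form, which we still call $w$. We take $\varepsilon_1$ so small that Lemma \ref{lem:cleaning} holds with $t=\delta_0/8$. Then $(z,1/4,\ell)$ is $C\varepsilon_1$-flat for every $z\in\Gamma\cap B_{1/4}$.

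Iterating Lemma \ref{lem:improvement} at $z$ produces affine functions $\ell_i$ with
$$\|\ell_{i+1}-\ell_i\|_{L^\infty(B_{\vartheta^i/4}(z))}\le C\varepsilon_1\vartheta^{3i/2}.$$
They converge to an affine function $\ell_z$ with $|\nabla\ell_z-e_n|\le C\varepsilon_1$, and $\ell_z(z)=0$ by (ii). Furthermore,
\begin{equation}\label{eq:expansion}
\Big(\fint_{B_s(z)}\big|w-\tfrac16(\ell_z)_+^3\big|^2\Big)^{1/2}\le C\varepsilon_1s^{7/2}\quad\text{for }s\le1/4.
\end{equation}

Let $z,z'\in\Gamma\cap B_{1/16}$ and $s=|z-z'|$. On the ball $B_{s/8}(z+\frac s2e_n)$ we have $\ell_z\ge s/4$, and hence $|(\ell_z)_+^3-(\ell_{z'})_+^3|\ge cs^2|\ell_z-\ell_{z'}|$. Using \eqref{eq:expansion} at both points, we get
$$|\nabla\ell_z-\nabla\ell_{z'}|\le C\varepsilon_1s^{1/2},\qquad|\ell_z(z')|\le C\varepsilon_1s^{3/2}.$$
In particular, each vertical line meets $\Gamma\cap B_{1/16}$ at most once. By Lemma \ref{lem:cleaning}, each vertical line with $|x'|<1/32$ passes from $\Lambda$ to $\Omega$ inside $B_{1/16}$. Thus $\Gamma$ is the graph of a $C^{1,1/2}$ function, with $\Omega$ above it and $w=0$ below it.

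By \eqref{eq:expansion} and Lemma \ref{lem:compact}, $w\le Cd^3$ near the origin, where $d=d(\cdot,\Gamma)$. Interior estimates give $|D^2w|\le Cd$ and $|D^3w|\le C$ in $\Omega$. So $v$ and $\p_{ij}w$ are Lipschitz up to $\Gamma$ and vanish there. In $\Omega$ they satisfy
\begin{equation}\label{eq:system}
\Delta v=-f,\qquad\Delta(\p_{ij}w)=\p_i(\p_jv).
\end{equation}
Applying (E2) first to $v$ and then to $\p_{ij}w$ gives $w\in C^{3,1/2}(\overline\Omega)$. By \eqref{eq:expansion}, the Taylor polynomial of $w$ at $z\in\Gamma$ is $\frac16\ell_z^3$, so $D^3w(z)\ne0$.
\end{proof}

\subsection{Higher regularity}
The sign of $f$ plays no role in the next step. For an approach to overdetermined problems of higher order through hodograph transforms, see \cite{KNS79}.

\begin{prop}\label{prop:smooth}
Let $w$ solve \eqref{eq:problem} with $f\in C^\infty$ of any sign. Assume that near $z_0\in\Gamma$ the set $\Omega$ is the epigraph of a $C^{1,\alpha}$ function $\gamma$, that $w\in C^{3,\alpha}(\overline\Omega)$, and that $D^2w=0$ and $D^3w\ne0$ on $\Gamma$. Then $z_0$ is regular.
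\end{prop}

\begin{proof}
Since $D^2w$ vanishes on $\Gamma$ and $D^3w$ is symmetric, we have $D^3w=a\,\nu\otimes\nu\otimes\nu$ on $\Gamma$. Here $a\ne0$, and $a>0$ because $w\ge0$. Hence $w$ is comparable to $d(\cdot,\Gamma)^3$ in $\Omega$.

Assume that $\gamma\in C^{k,\alpha}$ for some $k\ge1$. By \eqref{eq:system} and (E2), $v$ and then $\p_{ij}w$ belong to $C^{k,\alpha}(\overline\Omega)$. For $i<n$, the functions $u_1=\p_iw$ and $u_2=\p_nw$ satisfy the hypotheses of Theorem \ref{thm:BH_plate} in a small ball, with right hand sides $-\p_if$ and $-\p_nf$. On $\Gamma$,
$$\frac{\p_\nu^2u_1}{\p_\nu^2u_2}=\frac{\nu_i}{\nu_n}=-\p_i\gamma.$$
Therefore $\gamma\in C^{k+1,\alpha}$. The argument applies at every point of $\Gamma$ near $z_0$, so by induction $\Gamma$ and $w|_{\overline\Omega}$ are smooth in a fixed neighbourhood of $z_0$.
\end{proof}

\subsection{A doubling estimate}
Hypothesis \eqref{eq:flat} says nothing about the size of $w$ in the strip where the free boundary lies. The next lemma, a form of the Carleson estimate, provides the missing control.

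\begin{lem}\label{lem:doubling}
Assume the hypotheses of Theorem \ref{thm:main}, with $\delta$ below a universal constant. Then there is $t\in[\sqrt\delta,1/4]$ such that
$$\sup_{B_{2tr}(x_0)}w\le C\sup_{B_{tr}(x_0)}w\qquad\text{and}\qquad\sup_{B_{tr}(x_0)}w\ge c(tr)^4,$$
with $C$ and $c$ universal.
\end{lem}

\begin{proof}
We replace $w$ by the rescaling \eqref{eq:rescaling} with $z=x_0$ and $N=r^4$, rotated so that $e=e_n$. Theorem \ref{thm:BH} and Lemma \ref{lem:quotient} keep their form, with the same constants, and now apply in $B_6$. Let $m(t)=\sup_{B_t}w$. By Theorem \ref{thm:nondeg}, $m(t)\ge ct^4$ for $t\le1$.

\emph{Step 1: away from the strip.} The contact set contains $B_{1/4}(-e_n/2)$. By Lemma \ref{lem:density}, every point of $\Omega\cap B_1$ is screened at scale $4$. By Theorem \ref{thm:BH}, the function $\bar v=v+16C_1+1$ satisfies
$$\bar v\ge1,\qquad w\le C\bar v,\qquad|\Delta\bar v|\le M\qquad\text{in }\Omega\cap B_1.$$
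Let $A=\bar v(e_n/2)$. Since $\bar v\ge1$, the Harnack inequality holds for $\bar v$ without an additive term. Applying it along chains of balls in $B_1\cap\{x_n>\delta\}$, we find a universal $p$ such that
\begin{equation}\label{eq:chain}
C^{-1}x_n^pA\le\bar v(x)\le Cx_n^{-p}A\quad\text{in }B_{7/8}\cap\{x_n\ge2\delta\}.
\end{equation}
In particular, $w\le S:=C\delta^{-p}A$ in this set, and $S\ge1$.\emph{Step 2: inside the strip.} We claim that
\begin{equation}\label{eq:superlinear}
w^{1+\beta}\le CS^\beta\,\bar v\quad\text{in }\Omega\cap B_{3/4}.
\end{equation}
By Step 1, we only need to consider points $y\in\Omega\cap B_{3/4}$ with $y_n<2\delta$. Let $D=B_{1/8}(y)\cap\{x_n<2\delta\}$. For $x\in\Omega\cap\overline D$, the contact set contains $B_{2\delta}(x-6\delta e_n)$, so $x$ is screened at scale $16\delta$. With $b=C_1(16\delta)^2$, Theorem \ref{thm:BH} gives
$$0<w\le b\,(v+b)\quad\text{in }\Omega\cap\overline D.$$

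We apply Lemma \ref{lem:quotient} with this $b$ and with center $y$. Then $w/W\le b$ in $\Omega\cap\overline D$. For small $\delta$ we have $b\le K\sigma/64$, so $F\le0$ where $|x-y|=1/8$. Hence a maximum point of $F$ satisfies either $x_n=2\delta$ or $W<2b$. In the first case $w\le S$ by Step 1, and in the second $w\le2b^2\le S$. Thus
$$\frac{w(y)^{1+\beta}}{v(y)+b}=F(y)\le S^\beta b,$$
and \eqref{eq:superlinear} follows.

\emph{Step 3: absorption.} Let $1/2\le t<t'\le3/4$. By Lemma \ref{lem:basic}(a), $\bar v\le C(t'-t)^{-2}m(t')+C$ in $\Omega\cap B_t$. By \eqref{eq:superlinear} and Young's inequality,
$$m(t)\le\tfrac12m(t')+CS(t'-t)^{-2/\beta}.$$
A standard iteration \cite[Lemma 4.3]{HL} gives $m(1/2)\le CS\le C\delta^{-p}A$.

\emph{Step 4: choice of the scale.} Let $t_0=\sqrt\delta$. By \eqref{eq:chain}, Lemma \ref{lem:basic}(a) and $m(t_0)\ge ct_0^4$,
$$A\le Ct_0^{-p}\,\bar v(t_0e_n/2)\le Ct_0^{-p-4}m(t_0).$$
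Therefore $m(1/2)\le Ct_0^{-3p-4}m(t_0)$. If we had $m(2t)>2^{3p+5}m(t)$ for all the radii $t=2^it_0\le1/4$, then $m(1/2)\ge(4t_0)^{-3p-5}m(t_0)$. This is impossible for small $\delta$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that no $\delta$ works. Then there are solutions $w^j$ and non-regular free boundary points $x_j$ that satisfy \eqref{eq:flat} with $\delta_j\to0$ and $r_j\le\delta_j$. Let $t_j$ be given by Lemma \ref{lem:doubling}. Let $w_j$ be the rescaling \eqref{eq:rescaling} of $w^j$ at $x_j$, with radius $t_jr_j$ and $N=\sup_{B_{t_jr_j}(x_j)}w^j$. After a rotation,
$$\sup_{B_1}w_j=1,\qquad\sup_{B_2}w_j\le C,\qquad\lambda_j\le C,$$
and in $B_2$ we have $w_j=0$ for $x_n\le-\sqrt{\delta_j}$ and $w_j>0$ for $x_n\ge\sqrt{\delta_j}$.

By Lemma \ref{lem:compact}, applied in $B_2$, a subsequence converges in $C^1_{\rm loc}(B_2)$ and weakly in $H^2_{\rm loc}(B_2)$ to some $w_\infty\ge0$, with $w_\infty\not\equiv0$. Since $t_jr_j\to0$, we may also assume that the right hand sides converge uniformly to a constant $f_\infty\ge0$. The limit satisfies
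$$\Delta^2w_\infty\ge-f_\infty\ \text{ in }B_2,\qquad\Delta^2w_\infty=-f_\infty\ \text{ in }B_2^+,\qquad w_\infty=0\ \text{ in }B_2\setminus B_2^+.$$
By (E1), $w_\infty$ is smooth in $B_2^+$ up to $\{x_n=0\}$.

The function $v_\infty=\Delta w_\infty$ has no jump across $\{x_n=0\}$, because its Laplacian is a measure. Hence $w_\infty$, $\p_nw_\infty$ and $\p_n^2w_\infty$ vanish on this hyperplane. The equation then gives
$$w_\infty=\frac{a(x')}6x_n^3-\frac{f_\infty}{24}x_n^4+O(x_n^5)\quad\text{in }B_1^+,$$
with $a$ smooth.

We claim that $a(0)>0$. If $f_\infty>0$, this follows from $w_\infty\ge0$. If $f_\infty=0$, then $\lambda_j\to0$, and $v_\infty\ge0$ by \eqref{eq:v_below}. Moreover $v_\infty\not\equiv0$, since otherwise $w_\infty$ would be harmonic in $B_2$ and vanish in half of it. As $v_\infty$ is harmonic in $B_2^+$, the Hopf lemma gives $a(0)=\p_nv_\infty(0)>0$.

Let $\ell=a(0)^{1/3}x_n$. Then $|w_\infty-\frac16\ell_+^3|\le Cs^4$ in $B_s$. We fix $s$ so small that $Cs\le\frac12\varepsilon_1a(0)$ and $s\sup_j\lambda_j\le\varepsilon_1a(0)$. For large $j$, the triple $(0,s,\ell)$ for $w_j$ corresponds, in the original variables, to an $\varepsilon_1$-flat triple for $w^j$ at $x_j$. By Propositions \ref{prop:C1alpha} and \ref{prop:smooth}, $x_j$ is regular, a contradiction.

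Finally, near a regular point $D^2w$ is Lipschitz in $\overline\Omega$ and vanishes on $\Gamma$. Hence $w\in C^{2,1}$ there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stability}]
Choose coordinates centered at $x_0$, with inner normal $e_n$, and let $\delta$ be as in Theorem \ref{thm:main}. For a small $r\le\delta$, in $B_{2r}$ we have $w=0$ for $x_n\le-\delta r/4$ and $w>0$ for $x_n\ge\delta r/4$.

Let $j$ be large. By uniform convergence, $w_j>0$ in $B_{3r/2}\cap\{x_n\ge\delta r/2\}$. By uniform convergence and the growth estimate in Theorem \ref{thm:nondeg}, $w_j=0$ in $B_{3r/2}\cap\{x_n\le-\delta r/2\}$. Hence every free boundary point of $w_j$ in $B_{r/2}$ has $|x_n|\le\delta r/2$ and satisfies \eqref{eq:flat}. It is regular by Theorem \ref{thm:main}.
\end{proof}

\end{document}
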